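\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\sB}{\mathsf B}
\newcommand{\col}{\mathsf c}
\newcommand{\row}{\mathsf r}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}
\DeclareMathOperator{\ball}{ball}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

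\title{Approximate homomorphisms and the rigidity\\
of the Calkin algebras of $\ell_p$ and $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, under Todorcevic's Open Colouring Axiom, every automorphism of the
Calkin algebra $\B(E)/\K(E)$ is inner when $E=c_0$ or $E=\ell_p$,
$1\le p<\infty$. More generally, every homomorphism from this algebra to the
Calkin algebra of an arbitrary separable Banach space is spatially implemented,
with finite multiplicity. In particular, the Calkin algebra of $E$ determines $E$
among separable spaces. For $*$-homomorphisms on Hilbert space, the classification
is due to Farah and Vaccaro. When $E\ne\ell_1$, we conclude that the existence of
outer automorphisms is independent of ZFC. The main new ingredient, proved in ZFC,
is a dimension-free AMNM theorem for maps on $\B(\ell_p^n)$ that are only
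approximately linear. It does not follow from amenability, and its proof uses
Bourgain's $\Lambda(p)$ theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background, and the main theorem}

A pair of Banach algebras has Johnson's AMNM property \cite{J88} if linear maps
between them with bounded norm and small multiplicative defect are uniformly close
to homomorphisms. Choi, Horv\'ath and Laustsen \cite{CHL} established this for
$(\B(E),\B(X))$ when $X$ is separable and reflexive and $E$ belongs to a class
containing $c_0$ and the spaces $\ell_p$. One step in their proof shows that the
\textbf{Calkin algebra} $\Q(E)=\B(E)/\K(E)$ has no approximate representations on
a separable space, apart from small perturbations of zero. We take up the question
of which representations $\Q(E)$ has \emph{modulo compact operators}. In the
Hilbert space setting, this question is a principal application of stability
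theorems of AMNM type.

Eidelheit \cite{Ei} proved that every isomorphism $\B(E)\to\B(X)$ is implemented
by an isomorphism $E\to X$. Whether every automorphism of $\Q(\ell_2)$ is inner is
a question going back to Brown, Douglas and Fillmore \cite{BDF}, and the answer
depends on set theory. Phillips and Weaver \cite{PW} constructed outer
automorphisms from the Continuum Hypothesis (CH). Farah \cite{Fa} proved that there
are none under the Open Colouring Axiom (OCA), and Vaccaro \cite{Va} classified the
$*$-endomorphisms under the same axiom. The resulting rigidity theory is surveyed
in \cite{FGVV}. To our knowledge, no model of set theory was known in which all
automorphisms of $\Q(c_0)$, or of $\Q(\ell_p)$ for some $p\ne2$, are inner.

We recall OCA in Section~\ref{s:set}. It is consistent relative to ZFC and follows
from the Proper Forcing Axiom \cite{To}. Scalars are complex. We write $[T]$ for
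the class of $T$ modulo compact operators, and $S\equiv T$ if $S-T$ is compact. For
$r\in\N$, put $E^r=E\otimes\C^r$ and $a^{(r)}=a\otimes I_r$.

\begin{thm}\label{t:main}
Assume OCA. Let $E=c_0$ or $E=\ell_p$ with $1\le p<\infty$, let $X$ be any
separable Banach space, and let $\Phi:\Q(E)\to\Q(X)$ be a nonzero algebra
homomorphism. Then there are $r\in\N$ and bounded operators $U:E^r\to X$ and
$V:X\to E^r$ such that $VU\equiv I$ and
\[
\Phi([a])=[Ua^{(r)}V]\qquad\text{for all }a\in\B(E).
\]
\end{thm}

Conversely, every such triple $(r,U,V)$ defines a homomorphism.

\subsection{Consequences of the main theorem}

\begin{cor}\label{c:iso}
Assume OCA, and let $E$ and $X$ be as in Theorem~\ref{t:main}.
\begin{enumerate}
\item[(i)] Every isomorphism $\Q(E)\to\Q(X)$ is implemented by a Fredholm operator
$E\to X$. In particular, every automorphism of $\Q(E)$ is inner.
\item[(ii)] $\Q(X)\cong\Q(E)$ if and only if $X\cong E$.
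\item[(iii)] $\Q(E)$ is isomorphic to a subalgebra of $\Q(X)$ if and only if $E$ is
isomorphic to a complemented subspace of $X$.
\end{enumerate}
\end{cor}

\begin{proof}
If $\Phi$ is an isomorphism then $UV\equiv I$, so $U$ is Fredholm. Moreover
$a\mapsto[a^{(r)}]$ maps onto $\Q(E^r)=M_r(\Q(E))$, so $r=1$. This proves (i).
Part (ii) follows, since $E$ is isomorphic to $E\oplus\C^k$ and to each of its
closed subspaces of finite codimension. For (iii), $VU\equiv I$ implies that the
compression of $VU$ to some tail of the basis is invertible, so the identity of $E$
factors through $X$. The converse implications are clear.
\end{proof}

\begin{cor}\label{c:indep}
Let $E=c_0$ or $E=\ell_p$ with $1<p<\infty$. The statement that all automorphisms
of $\Q(E)$ are inner is independent of ZFC.
\end{cor}

\begin{proof}
Combine Corollary~\ref{c:iso} with Proposition~\ref{p:CH}.
\end{proof}

\begin{rem}
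Separability of $X$ is needed: $[a]\mapsto[a^{**}]$ embeds $\Q(c_0)$ in
$\Q(\ell_\infty)$, although $\ell_\infty$ has no complemented copy of $c_0$. We do
not know whether $\Q(\ell_1)$ can consistently have an outer automorphism.
\end{rem}

\subsection{Comments on the proof, and a nonlinear stability theorem}

Our overall scheme is that of Farah \cite{Fa}, which builds on work of Shelah and
Veli\v ckovi\'c \cite{Ve}. OCA gives a continuous lifting on an algebra of
block-diagonal operators. A stability theorem corrects the lifting one block at a
time. A second use of OCA makes the local solutions agree. The maps to be
corrected are not linear, so the results of \cite{J88,CHL} do not apply to them.

\begin{dfn}
A map $\phi$ between Banach algebras is an \textbf{$(L,\delta)$-homomorphism} if,
for all $a,b$ and all $\lambda\in\C$, we have $\phi(\lambda a)=\lambda\phi(a)$,
$\norm{\phi(a)}\le L\norm a$, and
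\[
\norm{\phi(a+b)-\phi(a)-\phi(b)}\le\delta(\norm a+\norm b),\qquad
\norm{\phi(ab)-\phi(a)\phi(b)}\le\delta\norm a\norm b .
\]
\end{dfn}

Write $e_i$ for the unit vectors and $e_{ij}$ for the matrix units. We give $\C^r$
and $\ell_p^n\otimes\C^r$ their $\ell_p$ norms.

\begin{thm}[AMNM without linearity]\label{t:ulam}
For $p\in[1,\infty]$, $L\ge1$ and $r\in\N$ there is a constant $C$ with the
following property. Let $n\in\N$, let $X$ be a Banach space, and let
$\phi:\B(\ell_p^n)\to\B(X)$ be an $(L,\delta)$-homomorphism with $C\delta\le1$.
Suppose that $\phi(e_{11})$ is within $\delta$ of an idempotent of rank $r$. Then
there are operators $U:\ell_p^n\otimes\C^r\to X$ and $V:X\to\ell_p^n\otimes\C^r$ of
norm at most $C$ such that $VU=I$ and
\[
\norm{\phi(a)-Ua^{(r)}V}\le C\delta\norm a\qquad\text{for all }a\in\B(\ell_p^n).
\]
\end{thm}

The point is that $C$ does not depend on $n$. For approximate $*$-homomorphisms of
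$C^*$-algebras, theorems of this type are proved in \cite{Fa,MV} and, more
recently, \cite{AFT}. In finite dimensions one averages over the unitary group and
writes a contraction as a combination of four unitaries. For $p\neq2$ this fails,
because the isometries of $\ell_p^n$ are monomial matrices. Nor is amenability a
substitute: Example~\ref{e:interp} exhibits matrix algebras with amenability
constant $1$ for which the theorem is false. The obstruction is the nonlinear twist
of Kalton and Peck \cite{KP}. We exclude it by computing a trace in two ways on a
Hilbertian subspace of $\ell_p^m$ of the critical dimension $m^{2/p}$.

A second difficulty is that $X$ need not have the approximation property, and
$\K(X)$ need not be separable. We deal with this by working with collectively
compact sets of operators.

Section~\ref{s:main} deduces Theorem~\ref{t:main} from Theorem~\ref{t:ulam}, which
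is proved in Section~\ref{s:ulam}.

\section{Definitions and preliminary results}

\subsection{Collectively compact sets}

Let $X$ be separable. The word ``strong'' refers to the strong operator topology,
in which the closed balls $\ball_L\B(X)$ are Polish spaces and multiplication is
jointly continuous on bounded sets. Fix finite-dimensional subspaces
$X_1\subseteq X_2\subseteq\cdots$ with dense union, and put
\[
\chi_m(T)=\sup_{\norm\xi\le1}\dist(T\xi,X_m),\qquad \chi(T)=\lim_m\chi_m(T).
\]
The seminorms $\chi_m$ decrease and are strongly lower semicontinuous. We have
$\chi(ST)\le\norm S\chi(T)$, and $\chi(T)=0$ exactly when $T$ is compact.

A set $\mathcal F\subseteq\B(X)$ is \textbf{collectively compact} if
$\bigcup_{T\in\mathcal F}T(\ball_1X)$ is relatively compact. Equivalently,
$\mathcal F$ is bounded and $\chi_m\to0$ uniformly on $\mathcal F$. We use three
elementary facts.
\begin{enumerate}
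\item[(C1)] Collective compactness is preserved by finite sums, by right
multiplication by a bounded set, and by left multiplication by a strongly compact
set.
\item[(C2)] If $\mathcal F$ is collectively compact and the operators $S_n$ on $X$
tend to $0$ strongly, then $\sup_{T\in\mathcal F}\norm{S_nT}\to0$.
\item[(C3)] If $h$ is a strongly continuous $\K(X)$-valued function on a compact
metric probability space, then $\int h$ is compact. Indeed,
$\chi_m(\int h)\le\int\chi_m(h)\to0$.
\end{enumerate}

\begin{dfn}
Let $Z=\prod_nZ_n$ be a countable product of finite sets. A function
$h:Z\to\B(X)$ is \textbf{tame} if it is strongly continuous and, for each $n$, the
set $\{h(z)-h(z'):z_k=z'_k\text{ for all }k>n\}$ is collectively compact.
\end{dfn}

By (C1), the tame functions form an algebra. Tameness is also preserved by
composition with maps $\prod Z'_n\to\prod Z_n$ that act coordinatewise.

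\begin{lem}\label{l:tame}
The range of a tame function with values in $\K(X)$ is collectively compact.
\end{lem}

\begin{proof}
Let $\eps>0$. The closed sets $\{z:\chi_m(h(z))\le\eps\}$ cover $Z$, so one of them
contains a basic open set. By tameness, every value of $h$ differs from a value on
this open set by a member of a fixed collectively compact set. Hence
$\lim_m\sup_z\chi_m(h(z))\le\eps$.
\end{proof}

Part (ii) of the next lemma is a version of a theorem of Johnson and Parrott
\cite{JP}.

\begin{lem}\label{l:series}
\begin{enumerate}
\item[(i)] If each $k_n$ is compact and every subseries of $\sum k_n$ converges
strongly to a compact operator, then $\{k_n:n\in\N\}$ is collectively compact.
\item[(ii)] Let $(P_n)_{n\in M}$ be pairwise orthogonal idempotents such that
$P_A=\sum_{n\in A}P_n$ converges strongly for each $A\subseteq M$. If
$TP_A\equiv P_AT$ for all $A$, then $\sum P_nTP_n$ converges strongly, and its sum
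is a compact perturbation of $TP_M$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), the function $A\mapsto\sum_{n\in A}k_n$ is tame. For (ii), put
$\sigma(y)=\sum y_nP_n$ for $y\in\{\pm1\}^M$. Then
$\sigma(y)T\sigma(y)\equiv TP_M$ and
$\int\sigma(y)T\sigma(y)\,dy=\sum P_nTP_n$, so (C3) applies.
\end{proof}

\subsection{Correcting approximate representations}

If $\norm t\le L$ and $\norm{t^2-t}\le\delta\le1/8$ in a Banach algebra, then
\begin{equation}\label{e:idem}
e=\tfrac12+(t-\tfrac12)\bigl(1+4(t^2-t)\bigr)^{-1/2}
\end{equation}
is an idempotent, and $e-t$ is a multiple of $t^2-t$ of norm $O(L\delta)$.

The next lemma goes back to Kazhdan \cite{Ka} and Johnson \cite{J88}. Its proof
iterates the improving operator of \cite{J88,CHL}.

\begin{lem}\label{l:group}
For each $L\ge1$ there is a constant $C$ with the following property. Let $f$ be
either a map from a finite group to a Banach algebra, or a strongly continuous map
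from a compact metrizable group to $\B(X)$, with $X$ separable. Put
$f^\vee(g,h)=f(gh)-f(g)f(h)$, and suppose that $\sup\norm f\le L$ and
$\sup\norm{f^\vee}\le\delta\le1/C$. Then there is a multiplicative map $\rho$ of
the same kind with $\sup\norm{\rho-f}\le C\delta$. In the second case, if $f^\vee$
has compact values then so does $\rho-f$.
\end{lem}

\begin{proof}
Apply \eqref{e:idem} to $f(1)$ and replace $f$ by $efe$. This changes $f$ by
$O(\delta)$, and we now work in an algebra with identity $e$. As long as
$\norm{f(1)-e}\le1/2$, we have $\norm{f(1)-e}\le2\norm{f^\vee(1,1)}$, and so
$f(h^{-1})f(h)=e+O(\delta)$. Put $\gamma(g)=\int f(h^{-1})f^\vee(h,g)\,dh$. Multiply
the identity
\[
f(h)f^\vee(g,k)-f^\vee(hg,k)+f^\vee(h,gk)-f^\vee(h,g)f(k)=0
\]
on the left by $f(h^{-1})$ and integrate. Invariance of Haar measure gives
\[
f^\vee(g,k)-f(g)\gamma(k)+\gamma(gk)-\gamma(g)f(k)=O(\delta^2).
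\]
Thus $\gamma=O(\delta)$ and $(f+\gamma)^\vee=O(\delta^2)$. For small $\delta$ the
iterates converge uniformly to the required $\rho$. If $f^\vee$ has compact values,
then so does every correction, by (C3).
\end{proof}

\subsection{Facts from set theory}\label{s:set}

An \textbf{open graph} on a separable metrizable space $\Omega$ is a symmetric,
irreflexive, open subset of $\Omega^2$. OCA states that for every open graph,
either there is an uncountable clique or $\Omega$ is a countable union of
independent sets. It implies that any $\aleph_1$ functions $\N\to\N$ have an upper
bound in the order $\le^*$ of eventual domination \cite{To}. We need the following
strengthening, due with its proof to Moore \cite{Mo}.

\begin{lem}\label{l:moore}
Assume OCA, and let $K_1\supseteq K_2\supseteq\cdots$ be open graphs on $\Omega$.
Either $\Omega$ is a countable union of sets, each independent for some $K_m$, or
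there is an uncountable $K_1$-clique, each uncountable subset of which contains an
edge of every $K_m$.
\end{lem}

\begin{proof}
In $\Omega\times\{0,1\}^\N$, join $(\omega,s)$ to $(\omega',s')$ if $s\ne s'$ and
$(\omega,\omega')\in K_m$, where $m$ is the first place at which $s$ and $s'$
differ. An uncountable clique gives the second alternative. Otherwise the product
is covered by independent sets $Z_j$. For each $\omega$, Baire's theorem gives $j$
and a finite string $t$ such that $\{s:(\omega,s)\in Z_j\}$ is dense among the
extensions of $t$. The points $\omega$ with given $(j,t)$ form a
$K_{|t|+1}$-independent set.
\end{proof}

We also use the following theorems of ZFC about Polish spaces \cite{Ke}. Analytic
sets have the Baire property. A Baire measurable function is continuous on a dense
$G_\delta$ set. If $R$ is analytic, then so is the set of $x$ for which the section
$R_x$ is comeagre (Novikov). An analytic set with nonempty sections has a selector
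that is measurable for the $\sigma$-algebra generated by the analytic sets
(Jankov--von Neumann).

\section{Towards a proof of the main theorem}\label{s:main}

Throughout this section we assume OCA and fix $E$, $X$ and $\Phi$ as in
Theorem~\ref{t:main}, with $p=\infty$ when $E=c_0$. We write $\Phi(a)$ for
$\Phi([a])$, and say that $T$ \textbf{represents} $a$ if $[T]=\Phi(a)$. Since
$E\cong E\oplus E$, every homomorphism from $\B(E)$ to a Banach algebra is
continuous \cite{J67}. We may therefore fix $L\geq1$ and, for each contraction $a$,
a representative $\Lambda(a)\in\ball_L\B(X)$.

Partition $\N$ into successive intervals $J_n$ with $|J_n|=n$. For $A\subseteq\N$,
let $\D_A$ be the algebra of bounded block-diagonal operators $(a_n)_{n\in A}$,
where $a_n\in\B(\ell_p^n)$ acts on the coordinates in $J_n$, and let $1_A$ be its
identity. Choose finite $2^{-n}$-dense sets $G_n\subseteq\ball_1\B(\ell_p^n)$
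containing $0$ and $\pm I$. Give $G_A=\prod_{n\in A}G_n\subseteq\D_A$ the product
topology.

A \textbf{cube} is a set $t+G_B$, where $B$ is infinite and
$t\in G_{\N\setminus B}$. If $A$ is infinite, then a set which is comeagre in a
nonempty open subset of $G_A$ contains a cube. To see this, define $t$ on
successive finite segments of $A$, leaving one coordinate free after each. Choose
the first segment to enter the open set. Choose the later ones to enter the
successive dense open sets, whatever the values at the finitely many earlier free
coordinates.

\subsection{A tame lifting}

The graphs in the next proof are adapted from \cite{Ve,Fa}.

\begin{prop}\label{p:tame}
There are an infinite set $N\subseteq\N$ and a tame function $g:G_N\to\B(X)$ such
that $g(0)=0$ and $g(x)$ represents $x$ for all $x\in G_N$.
\end{prop}

\begin{proof}
\step{Step 1: applying OCA}
Identify $\N$ with the binary tree, so that branches are subsets of $\N$. For
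distinct branches $b,b'$, the set $b\cap b'$ is finite and is a locally constant
function of $(b,b')$. Put $\Lambda_A=\Lambda(1_A)$. Let $\Omega$ be the set of
triples $\omega=(b,A,x)$, where $b$ is a branch, $A\subseteq b$ and $x\in G_A$.
Topologize it by $\omega\mapsto(b,A,x,\Lambda_A,\Lambda(x))$, using the strong
topology in the last two places. For $\omega'=(b',A',x')$ put
\[
\Delta(\omega,\omega')=\Lambda(x)\Lambda_{A'}-\Lambda_A\Lambda(x').
\]
Given $\eps>0$, let $K_m^\eps$ consist of the pairs such that $b\ne b'$,
$x_n=x_n'$ for all $n\in A\cap A'$, and
$\max\{\chi_m(\Delta(\omega,\omega')),\chi_m(\Delta(\omega',\omega))\}>\eps$.
These are open graphs, decreasing in $m$.

Suppose that $H$ is an uncountable $K_1^\eps$-clique. There is $z\in G_\N$ with
$z1_A=x$ for all $(b,A,x)\in H$. The operators
$k_\omega=\Lambda_A\Lambda(z)-\Lambda(x)$ and
$l_\omega=\Lambda(z)\Lambda_A-\Lambda(x)$ are compact and uniformly bounded, and
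\[
\Delta(\omega,\omega')=\Lambda_Al_{\omega'}-k_\omega\Lambda_{A'}
\qquad(\omega,\omega'\in H).
\]
Given $\eta>0$, we can find $m_0,m$ such that uncountably many $\omega\in H$
satisfy $\chi_{m_0}(l_\omega)\le\eta$, $\chi_m(k_\omega)\le\eta$, and
$\dist(\Lambda_A\xi,X_m)\le\eta\norm\xi$ for $\xi\in X_{m_0}$. For any two of these,
$\chi_m(\Delta(\omega,\omega'))=O(\eta)$, so they are not joined in $K_m^\eps$ when
$\eta$ is small. Hence the first alternative of Lemma~\ref{l:moore} holds.

Taking $\eps=1,\frac12,\frac13,\dots$, we obtain $K_{m_j}^{\eps_j}$-independent
sets $\Omega_j$ ($j\in\N$) such that, for every $\eps>0$, those with
$\eps_j\le\eps$ cover $\Omega$.

\step{Step 2: countably many Borel approximations}
Fix a base $(O_l)$ for the strong topology of $\ball_L\B(X)$, with $O_1$ the whole
ball. A \emph{cell} with parameters $(j,l,n)$ is a set obtained from
$\{(b,A,x)\in\Omega_j:\Lambda_A\in O_l\}$ by prescribing $A\cap[1,n]$ and
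$x_1,\dots,x_n$. There are finitely many cells with given parameters. So there is a
branch $b$ such that every cell containing a triple with branch $b$ also contains
one with another branch. Choose such a triple in each of these cells, and call it
the witness of the cell.

Choose $n_1<n_2<\cdots$ in $b$ so that $n_{i+1}>\max(b\cap b')$ whenever $b'$ is
the branch of the witness of a cell with parameters $(j,l,n_i)$, where $j,l\le i$.
Put $A=\{n_1,n_2,\dots\}$ and
\[
Y_j=\{x\in G_A:(b,A,x)\in\Omega_j\}.
\]
Choose $l_i\le i$ such that $\Lambda_A\in O_{l_i}$ and each neighbourhood of
$\Lambda_A$ contains $O_{l_i}$ for all large $i$.

For $x\in Y_j$ and $i\ge j$, let $(b^i,A^i,x^i)$ be the witness of the cell with
parameters $(j,l_i,n_i)$ containing $(b,A,x)$, and put
$f_{ji}(x)=\Lambda_A\Lambda(x^i)$. This depends only on $x_1,\dots,x_{n_i}$, so
$f_{ji}$ extends to a locally constant function on $G_A$. We have
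$A\cap A^i\subseteq[1,n_i]$, where $x$ and $x^i$ agree. Independence of $\Omega_j$
gives
\[
\chi_{m_j}\bigl(\Lambda(x)\Lambda_{A^i}-f_{ji}(x)\bigr)\le\eps_j .
\]
Also $\Lambda_{A^i}\to\Lambda_A$ strongly. Let $R_j$ be the Borel set of
$(x,T)\in G_A\times\ball_{L^2}\B(X)$ such that
\[
\limsup_i\dist\bigl(T\xi-f_{ji}(x)\xi,X_{m_j}\bigr)\le\eps_j
\]
for all $\xi$ in a fixed countable dense subset of $\ball_1X$. Then:
\begin{enumerate}
\item[(a)] if $x\in Y_j$, the section $(R_j)_x$ contains a representative of $x$,
namely $\Lambda(x)\Lambda_A$;
\item[(b)] if $T,T'\in(R_j)_x$, then $\chi(T-T')\le2\eps_j$.
\end{enumerate}

\step{Step 3: a single approximation}
We claim that for each infinite $B\subseteq A$ and each $\eps>0$ there are an
infinite $B'\subseteq B$ and an analytic set $R\subseteq G_{B'}\times\ball_L\B(X)$
such that
\begin{equation}\label{e:R}
T\equiv\Lambda(x)\ \Longrightarrow\ (x,T)\in R\ \Longrightarrow\
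\chi(T-\Lambda(x))\le2L\eps .
\end{equation}
There are a cube $t+G_{B_0}\subseteq G_B$ and an index $j$ with $\eps_j\le\eps$
such that $Y_j$ meets every subcube. Otherwise we could choose a decreasing
sequence of cubes avoiding these sets $Y_j$ in turn, and by compactness they would
fail to cover $G_B$. Split $B_0$ into infinite sets $B'$ and $B''$. Put $(x,T)$ in
$R$ if the set
\[
Z(x,T)=\{y\in G_{B''}:\Lambda_{B'}S\equiv T\text{ for some }S\in(R_j)_{t+x+y}\}
\]
is comeagre. Then $R$ is analytic. The set $Y(x)=\{y:t+x+y\in Y_j\}$ meets every
cube in $G_{B''}$. If $T\equiv\Lambda(x)$, then $Y(x)\subseteq Z(x,T)$ by (a). The
complement of $Z(x,T)$ then has the Baire property and contains no cube, so it is
meagre. Conversely, if $Z(x,T)$ is comeagre then it meets $Y(x)$, and (a) and (b)
give the inequality in \eqref{e:R}. This proves the claim.

Apply the claim repeatedly with $\eps=1/k$, obtaining
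$B_1\supseteq B_2\supseteq\cdots$ and sets $R^k$. Choose an infinite $B$ with each
$B\setminus B_k$ finite. For $x\in G_B$ and $\norm T\le L$, the operator $T$
represents $x$ if and only if $(x1_{B_k},T)\in R^k$ for all $k$. This is an
analytic condition. Let $f:G_B\to\ball_L\B(X)$ be a Jankov--von Neumann selector
for it.

\step{Step 4: tameness}
There is a dense $G_\delta$ subset of $G_B$ on which $f$ and all the functions
$x\mapsto\chi_m\bigl(f(x)-f(x1_{(n,\infty)})\bigr)$ are continuous. Take a cube
$t+G_N$ inside it. For fixed $n$ these functions decrease to $0$ as $m\to\infty$,
and by Dini's theorem they do so uniformly on the cube. Thus $g(x)=f(t+x)-f(t)$ has
the required properties.
\end{proof}

\subsection{A lifting that acts one block at a time}

\begin{prop}\label{p:blocks}
There are an infinite set $M\subseteq\N$, pairwise orthogonal finite-rank
idempotents $(P_n)_{n\in M}$ tending strongly to $0$, and
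$(L',\delta_n)$-homomorphisms $\phi_n:\B(\ell_p^n)\to P_n\B(X)P_n$ with $L'$ fixed
and $\delta_n\to0$, such that $\sum_{n\in M}\phi_n(a_n)$ converges strongly and
represents $a$, for every $a\in\D_M$.
\end{prop}

The conclusion persists when $M$ is replaced by an infinite subset. We call such a
replacement \emph{thinning}.

\begin{proof}
Take $N$ and $g$ from Proposition~\ref{p:tame}, and put $N_k=N\cap[k,\infty)$. By
Lemma~\ref{l:tame}, the operators $g(x)g(y)g(z)-g(xyz)$, for
$x,y,z\in\{0,\pm I\}^N$, form a collectively compact set. On the compact group
$\{\pm I\}^{N_k}$ define $f(x)=g(1_{N_k})g(x)$. Then
\[
f(x)f(z)-f(xz)=g(1_{N_k})\bigl(g(x)g(1_{N_k})g(z)-g(xz)\bigr).
\]
Since $g(1_{N_k})\to0$ strongly, this is uniformly small for large $k$, by (C2).
Fix such a $k$. Lemma~\ref{l:group} gives a strongly continuous multiplicative map
$\rho$ on this group such that $\rho(x)$ represents $x$.

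For $A\subseteq N_k$ put $P_A=\frac12\bigl(\rho(1_{N_k})-\rho(1_{N_k}-2\cdot1_A)\bigr)$.
These are commuting idempotents, and $P_A$ represents $1_A$. The idempotents
$P_n=P_{\{n\}}$ are compact, hence of finite rank, and they tend strongly to $0$.
For fixed $n$, the idempotent $P_mP_n$ tends to $0$ in norm, so it vanishes for
large $m$. Choose an infinite $M\subseteq N_k$ on which the $P_n$ are pairwise
orthogonal. Then $P_A=\sum_{n\in A}P_n$ for finite $A\subseteq M$ by
multiplicativity, and for all $A\subseteq M$ by continuity. In particular
$A\mapsto P_A$ is tame.

For $n\in M$ and $s\in G_n$ put $g_n(s)=P_ng(s)P_n$. For $x,y,z\in G_M$ and
$\lambda,\mu\in\C$ we have
\begin{equation}\label{e:asymp}
\begin{aligned}
\norm{z_n-x_ny_n}\to0&\ \Longrightarrow\ \norm{g_n(z_n)-g_n(x_n)g_n(y_n)}\to0,\\
\norm{z_n-\lambda x_n-\mu y_n}\to0&\ \Longrightarrow\
\norm{g_n(z_n)-\lambda g_n(x_n)-\mu g_n(y_n)}\to0 .
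\end{aligned}
\end{equation}
For the first line, apply Lemma~\ref{l:tame} to
$A\mapsto g(z1_A)-g(x1_A)P_Ag(y1_A)$, take $A=\{n\}$, multiply by $P_n$ on both
sides and use (C2). The second line is proved in the same way. The same argument,
applied to $(A,x)\mapsto P_Ag(x)-g(x1_A)$, gives
\begin{equation}\label{e:err1}
\sup_{x\in G_M}\norm{P_ng(x)P_n-g_n(x_n)}\to0 .
\end{equation}

In each one-dimensional subspace of $\B(\ell_p^n)$ choose a unit vector $a$, choose
$\bar a\in G_n$ within $2^{-n}$ of it, and put
$\phi_n(\lambda a)=\lambda g_n(\bar a)$. Then
\begin{equation}\label{e:err2}
\sup\{\norm{\phi_n(a)-g_n(s)}:\norm a\le1,\ s\in G_n,\ \norm{a-s}\le2^{-n}\}\to0 .
\end{equation}
Indeed, a sequence of counterexamples has a subsequence along which the scalars
$\lambda$ converge, and this contradicts the second line of \eqref{e:asymp}. By
\eqref{e:asymp} and \eqref{e:err2}, the additive and multiplicative defects of
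$\phi_n$ tend to $0$ along all bounded sequences. By homogeneity, $\phi_n$ is
therefore an $(L',\delta_n)$-homomorphism with $\delta_n\to0$.

Thin $M$ so that the quantities in \eqref{e:err1} and \eqref{e:err2} are summable.
Given a contraction $a\in\D_M$, choose $x\in G_M$ with $\norm{a_n-x_n}\le2^{-n}$.
By Lemma~\ref{l:series}(ii), $\sum_{n\in M}P_ng(x)P_n$ represents $x$, and hence
$a$. It differs from $\sum\phi_n(a_n)$ by an absolutely convergent series of
finite-rank operators.
\end{proof}

\subsection{Implementing the homomorphism on block-diagonal operators}

A \emph{partition} will mean a partition $\pi$ of $\N$ into finite intervals. Let
$\D[\pi]$ be the algebra of operators on $E$ that are block diagonal for $\pi$. An
injection $\iota$ from a subset of $\N$ into $\N$ defines a \emph{coordinate map}
$W$, which sends $e_i$ to $e_{\iota(i)}$ and kills the other unit vectors. We write
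$W'$ for the coordinate map of $\iota^{-1}$. Both are contractions.

\begin{prop}\label{p:local}
There are $r\in\N$ and $C>0$ with the following property. For every partition
$\pi$ there are operators $U_\pi:E^r\to X$ and $V_\pi:X\to E^r$ of norm at most $C$
such that $V_\pi U_\pi\equiv I$ and $\Phi(a)=[U_\pi a^{(r)}V_\pi]$ for all
$a\in\D[\pi]$.
\end{prop}

\begin{proof}[Proof, assuming Theorem~\ref{t:ulam}]
Take $M$, $P_n$ and $\phi_n$ from Proposition~\ref{p:blocks}, and put
$t_n=\min J_n$.

\step{Step 1: the multiplicity is constant}
By \eqref{e:idem} and thinning, there are idempotents $q_n\in P_n\B(X)P_n$ with
$\sum\norm{q_n-\phi_n(e_{11})}<\infty$. Let $n^+$ be the successor of $n$ in $M$,
and let $W$ be the coordinate map of $t_n\mapsto t_{n^+}$. Lemma~\ref{l:series}(i)
applies to $k_n=\Lambda(W)q_n\Lambda(W')-q_{n^+}$. As $q_n\to0$ strongly, we get
$\norm{q_{n^+}k_n}\to0$. For large $n$ the operator
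$q_{n^+}\Lambda(W)q_n\Lambda(W')$ is therefore injective on the range of $q_{n^+}$.
So the ranks of the $q_n$ are eventually non-increasing, and we may assume that
they all equal $r$. If $r=0$, then $\Phi$ kills a coordinate projection of infinite
rank. The identity factors through such a projection, so $\Phi=0$. Hence $r\ge1$.

Apply Theorem~\ref{t:ulam} on each space $P_nX$, and thin $M$ to make the errors
summable. We obtain uniformly bounded operators $U_n=P_nU_n$ and $V_n=V_nP_n$, with
$V_nU_n=I$, such that
\[
\Theta(a)=\sum_{n\in M}U_na_n^{(r)}V_n
\]
converges strongly and represents $a$, for all $a\in\D_M$. The linear map $\Theta$
is bounded, by the uniform boundedness principle. From now on we identify
$\ell_p^n$ with $\ell_p(J_n)$.

\step{Step 2: the blocks form an $\ell_p$-sum}
Define $u_n:\C^r\to X$ and $v_n:X\to\C^r$ by $u_ny=U_n(e_{t_n}\otimes y)$ and
$v_n=(e_{t_n}^*\otimes I)V_n$. For finite $F\subseteq M$, let
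$u_F:\ell_p(F;\C^r)\to X$ be the row $(u_n)_{n\in F}$, and let
$v_F:X\to\ell_p(F;\C^r)$ be the column $(v_n)_{n\in F}$. We claim that these are
bounded independently of $F$.

If not, there are finite sets $F_1<F_2<\cdots$ with
$\norm{u_{F_k}}+\norm{v_{F_k}}\to\infty$. Choose $m_1<m_2<\cdots$ in $M$ with
$m_k\ge|F_k|$, and distinct points $s_n\in J_{m_k}$ for $n\in F_k$. Let $W$ be the
coordinate map of $t_n\mapsto s_n$, and for $n\in F_k$ put
\[
\tilde u_ny=\Lambda(W')U_{m_k}(e_{s_n}\otimes y),\qquad
\tilde v_n=(e_{s_n}^*\otimes I)V_{m_k}\Lambda(W).
\]
The rows $\tilde u_{F_k}$ and columns $\tilde v_{F_k}$ are uniformly bounded. For
$A\subseteq\bigcup F_k$, the series $\sum_A\tilde u_n\tilde v_n$ and
$\sum_Au_nv_n$ converge strongly, and both represent $\sum_Ae_{t_nt_n}$. So the
operators $\tilde u_n\tilde v_n-u_nv_n$ form a collectively compact set. Since
$v_n\to0$ strongly and $v_nu_n=I_r$, it follows that
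\[
(v_n\tilde u_n)(\tilde v_nu_n)\to I_r .
\]
Thus the $r\times r$ matrices $v_n\tilde u_n$ and $\tilde v_nu_n$ have uniformly
bounded inverses for large $n$. For a choice of signs $\sigma$ on $F_k$, the
operator $T_\sigma=\sum_{n\in F_k}\sigma_nu_nv_n$ has norm at most $\norm\Theta$.
The averages over $\sigma$ of $T_\sigma\tilde u_{F_k}\diag(\sigma)$ and
$\diag(\sigma)\tilde v_{F_k}T_\sigma$ are
\[
u_{F_k}\diag(v_n\tilde u_n)\qquad\text{and}\qquad\diag(\tilde v_nu_n)v_{F_k}.
\]
Hence $u_{F_k}$ and $v_{F_k}$ are uniformly bounded, a contradiction. This proves
the claim.

For unit vectors $x_n\in\ell_p(J_n)$, unit functionals $f_n$ on $\ell_p(J_n)$ and
$y_n\in\C^r$ ($n\in F$), we have
\[
\sum_{n\in F}U_n(x_n\otimes y_n)=\Theta\bigl((x_n\otimes e_{t_n}^*)_n\bigr)u_F(y_n)_n,
\qquad
\bigl((f_n\otimes I)V_n\bigr)_{n\in F}=v_F\,\Theta\bigl((e_{t_n}\otimes f_n)_n\bigr).
\]
Treating the $r$ coordinates of $\C^r$ separately, we see that the row
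$U=(U_n)_{n\in M}$ and the column $V=(V_n)_{n\in M}$ are bounded. As $V_n\to0$
strongly, $V$ maps into $E^r$ also when $E=c_0$. Extend $U$ by zero on the other
blocks. Then $VU=1_M^{(r)}$ and $\Theta(a)=Ua^{(r)}V$.

\step{Step 3: arbitrary partitions}
Let $W$ be a coordinate map that sends the intervals of $\pi$ into distinct blocks
$J_n$ with $n\in M$. Then $W'W=I$ and $W\D[\pi]W'\subseteq\D_M$. Put
$U_\pi=\Lambda(W')UW^{(r)}$ and $V_\pi=W'^{(r)}V\Lambda(W)$. The identity
$a=W'(WaW')W$ shows that $U_\pi a^{(r)}V_\pi$ represents $a\in\D[\pi]$. Finally,
$V_\pi U_\pi\equiv W'^{(r)}V\Theta(WW')UW^{(r)}=I$.
\end{proof}

\subsection{Deducing the main theorem}\label{s:deduce}

For a partition $\pi$, let $\Gamma_\pi$ be the set of pairs $(i,j)$ lying in a
common interval of $\pi$. Let $\mathcal H$ be the set of strictly increasing
functions $h:\N\to\N$ with $h(1)>1$, and put
\[
\Gamma_h=\{(i,j):\max(i,j)\le h(\min(i,j))\}.
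\]
Each $\Gamma_\pi$ lies in some $\Gamma_h$. Each $\Gamma_h$ lies in some
$\Gamma_\pi\cup\Gamma_{\pi'}$: cut $\N$ at the even, respectively the odd, iterates
$h^k(1)$. If $h\le^*h'$ then $\Gamma_h\setminus\Gamma_{h'}$ is finite. A limit
``on'' a countable set is taken along its cofinite subsets.

Step 2 below is a metric form of Todorcevic's argument for coherent families of
functions \cite[Chapter~8]{To}; compare the coherent families of unitaries in
\cite{Fa}.

\begin{proof}[Proof of Theorem~\ref{t:main}, assuming Theorem~\ref{t:ulam}]
\step{Step 1: reduction to diagonal operators}
Let $U,V$ be the operators of Proposition~\ref{p:local} for the partition into
singletons. Since $[UV]=\Phi(I)$, the formula $\Psi(a)=[V]\Phi(a)[U]$ defines a
unital homomorphism into $\Q(E^r)$, and $\Phi(a)=[U]\Psi(a)[V]$.

The class $[VU_\pi]$ has inverse $[V_\pi U]$, and it conjugates $[a^{(r)}]$ to
$\Psi(a)$ for $a\in\D[\pi]$. For diagonal $a$ we have $\Psi(a)=[a^{(r)}]$. By
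Lemma~\ref{l:series}(ii), $VU_\pi$ and $V_\pi U$ are therefore compact
perturbations of their diagonals, which are sequences of $r\times r$ matrices.
After changing finitely many terms, we obtain $d^\pi=\diag(d_i^\pi)$, bounded
together with its inverse independently of $\pi$, such that
\[
\Psi(a)=[d^\pi a^{(r)}(d^\pi)^{-1}]\qquad(a\in\D[\pi]).
\]
Put $c_\pi(i,j)=d_i^\pi(d_j^\pi)^{-1}$. Evaluating $\Psi$ at $\sum_ke_{i_kj_k}$,
for a sequence of disjoint pairs $(i_k,j_k)\in\Gamma_\pi\cap\Gamma_{\pi'}$, shows
that $c_\pi-c_{\pi'}\to0$ on $\Gamma_\pi\cap\Gamma_{\pi'}$.

\step{Step 2: there is a bounded $c:\N^2\to M_r$ with $c-c_\pi\to0$ on
$\Gamma_\pi$ for every $\pi$}
For $h\in\mathcal H$, cover $\Gamma_h$ by two sets $\Gamma_\pi,\Gamma_{\pi'}$. Let
$c_h$ equal $c_\pi$ on $\Gamma_h\cap\Gamma_\pi$, $c_{\pi'}$ on the rest of
$\Gamma_h$, and $0$ elsewhere. Topologize $\mathcal H$ by pointwise convergence of
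$(h,c_h)$. Given $\eps>0$, join $h$ to $h'$ if $\norm{c_h-c_{h'}}>\eps$ at some
point of $\Gamma_h\cap\Gamma_{h'}$. This graph is open.

Any $\aleph_1$ members of $\mathcal H$ have a $\le^*$-upper bound
$k\in\mathcal H$. For these $h$, the functions $(c_h-c_k)\mathbf 1_{\Gamma_h}$ lie
in the separable space $c_0(\N^2;M_r)$. Two of them are within $\eps$, and the
corresponding members are not joined. By OCA, $\mathcal H$ is thus a countable
union of independent sets. Countable subsets of $\mathcal H$ are $\le^*$-bounded,
so one of these sets, $\mathcal H_0$, is cofinal. Put $c^\eps(i,j)=c_h(i,j)$ for
some $h\in\mathcal H_0$ with $(i,j)\in\Gamma_h$, or $0$ if there is no such $h$.
Then
\[
\limsup\nolimits_{\Gamma_\pi}\norm{c^\eps-c_\pi}\le\eps\qquad\text{for every }\pi.
\]
Now observe the following.
\begin{enumerate}
\item[($*$)] If the minima of a sequence of finite sets tend to infinity, then some
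partition has infinitely many intervals that each contain one of the sets.
\end{enumerate}
By ($*$), the sequence $(c^{1/k})_k$ is Cauchy for the seminorm
$\limsup_{\min(i,j)\to\infty}\norm{c(i,j)}$. This is a quotient seminorm of
$\ell_\infty(\N^2;M_r)$, so it is complete. Any limit $c$ has the required
property.

\step{Step 3: a single implementing operator}
By ($*$) and the definition of $c_\pi$, we have $c(i,i)\to I_r$, and
$c(i,k)c(k,j)-c(i,j)\to0$ as $\min(i,j,k)\to\infty$. Along a free ultrafilter put
$d_i=\lim_kc(i,k)$ and $d_j'=\lim_kc(k,j)$. Then $d_id'_j-c(i,j)\to0$ as
$\min(i,j)\to\infty$. In particular $d=\diag(d_i)$ and $d'=\diag(d_i')$ are
mutually inverse modulo compact operators, and
$d_i'd_i^\pi-d_j'd_j^\pi\to0$ on $\Gamma_\pi$. So $d'd^\pi$ is a compact
perturbation of a diagonal operator that is constant on the intervals of $\pi$.
Such an operator commutes with $a^{(r)}$ for $a\in\D[\pi]$. Replacing $U,V$ by
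$Ud,d'V$, we may therefore assume that
\[
\Psi(a)=[a^{(r)}]\qquad\text{for all $\pi$ and all $a\in\D[\pi]$.}
\]

\step{Step 4: arbitrary operators}
Let $a\in\B(E)$, write $\Psi(a)-[a^{(r)}]=[T]$, and suppose that $T$ is not
compact. Then there are $y\in\C^r$ and a normalized block sequence $(x_k)$ in $E$
such that $(T(x_k\otimes y))$ has no convergent subsequence. We may assume that
$(ax_k)$ converges coordinatewise to some $z\in E$. Unless $E=\ell_1$, the sequence
$(x_k)$ is weakly null, and so $z=0$. A gliding hump argument gives a further
subsequence and a partition $\pi=(I_k)$ such that $x_k$ is supported in $I_k$, and
$ax_k-z$ is within $2^{-k}$ of a vector $z_k$ supported in $I_k$. Choose unit
functionals $f_k$ supported in $I_k$ with $f_k(x_k)=1$, and put
$b=\sum x_k\otimes f_k\in\D[\pi]$. Then
\[
ab\equiv\sum z_k\otimes f_k\in\D[\pi];
\]
when $E=\ell_1$ we use here that $z\otimes\sum f_k$ is a bounded operator of rank
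at most one. Hence $\Psi(a)[b^{(r)}]=\Psi(ab)=[(ab)^{(r)}]$, so $Tb^{(r)}$ is
compact. This is impossible, since $bx_k=x_k$. Thus $\Psi(a)=[a^{(r)}]$ for all
$a$, as required.
\end{proof}

\section{The proof of the stability theorem}\label{s:ulam}

This section uses no additional axioms. Let $\phi:\B(\ell_p^n)\to\sB$ be an
$(L,\delta)$-homomorphism into a Banach algebra. We write $S\approx T$ for
$\norm{S-T}=O(\delta)$, and we assume that $\delta$ is sufficiently small. All
implied constants depend only on $p$ and $L$, and in Section~\ref{s:vectors} also
on $r$. Let $p'$ be the conjugate index, and let $\G$ be the group of signed
permutation matrices.

\subsection{Finding the candidate homomorphism}

\begin{lem}\label{l:rho}
There is an algebra homomorphism $\rho:\B(\ell_p^n)\to\sB$ with
$\rho(g)\approx\phi(g)$ for all $g\in\G$.
\end{lem}

\begin{proof}
Lemma~\ref{l:group} gives a multiplicative $\rho$ on $\G$ with $\rho\approx\phi$.
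Put $e=\rho(I)$ and $q_i=\frac12(e-\rho(I-2e_{ii}))\approx\phi(e_{ii})$. The $q_i$
are commuting idempotents. An idempotent of norm less than $1$ is zero, so
$q_iq_j=0$ for $i\ne j$, and $\frac12(e+\rho(-I))=0$. Since
$\rho(-I)=\prod(e-2q_i)=e-2\sum q_i$, we get $\sum q_i=e$.

Let $H\le\G$ be the stabilizer of $e_1$. For $h\in H$, $\rho(h)$ commutes with
$q_1$, and $\rho(h)q_1\approx q_1$. The average of $\rho(h)q_1$ over $H$ is thus a
subidempotent of $q_1$ close to $q_1$, hence equal to it. It follows that
$\rho(h)q_1=q_1$ for all $h\in H$. Choose permutation matrices $g_i$ with
$g_ie_1=e_i$. The elements $q_{ij}=\rho(g_i)q_1\rho(g_j^{-1})$ are matrix units
with $q_{ii}=q_i$. If $ge_j=\pm e_i$, then $g_i^{-1}gg_j\in\pm H$, and so
$\rho(g)q_j=\pm q_{ij}$. Hence the homomorphism $e_{ij}\mapsto q_{ij}$ extends
$\rho$.
\end{proof}

Fix any such $\rho$, and put $q=\rho(e_{11})$. We have as yet no bound on
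$\norm\rho$. Call a matrix $a$ of norm $O(1)$ \textbf{good} if
$\phi(a)\approx\rho(a)$. Sums and products of boundedly many good matrices are
good. Each $e_{ij}$ is good, being an average of two elements of $\G$.

Bounded diagonal matrices are also good. Indeed, let $\eta<\infty$ be the supremum
of $\norm{\phi(D)-\rho(D)}$ over real diagonal contractions $D$. Each such $D$ is
the average of a diagonal sign matrix and another real diagonal contraction, so
$\eta\le\eta/2+O(\delta)$.

For $x\in\ell_p^n$ and $f\in\ell_{p'}^n$, define the \textbf{column}
$\col(x)=\sum x_ie_{i1}$ and the \textbf{row} $\row(f)=\sum f_ie_{1i}$. Thus
$\row(f)\col(x)=f(x)e_{11}$. Composing $\phi$ and $\rho$ with transposition gives
maps $\B(\ell_{p'}^n)\to\sB^{\rm op}$ with the same properties. This symmetry
exchanges rows and columns.

\subsection{Flat vectors}

For $m\le n$, put $\col_m=m^{-1/p}\sum_{i\le m}e_{i1}$ and
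$\row_m=m^{-1/p'}\sum_{i\le m}e_{1i}$. We use the following theorem of Bourgain
\cite{Bo}.
\begin{quote}\itshape
For $2<p<\infty$ there is a constant $C_p$ such that any $m$ orthogonal functions
bounded by $1$ on a probability space include $k\ge m^{2/p}$ functions
$h_1,\dots,h_k$ satisfying $\norm{\sum y_jh_j}_{L_p}\le C_p\norm y_2$ for all
$y\in\C^k$.
\end{quote}

\begin{prop}\label{p:flat}
If $m\le n$ is a power of $2$, then $\col_m$ and $\row_m$ are good.
\end{prop}

\begin{proof}
By transposition we may assume that $p\ge2$. Put
\[
\eta_m=\norm{\phi(\col_m)-\rho(\col_m)}+\norm{\phi(\row_m)-\rho(\row_m)}.
\]
Then $\eta_1=O(\delta)$. Also $\eta_{2m}=O(\eta_m+\delta)$, because
$\col_{2m}=2^{-1/p}(\col_m+g\col_m)$ for some $g\in\G$, and similarly for rows. By
induction, it suffices to find a constant $\eta_0\in(0,1]$ such that
\[
\eta_m\le\eta_0\quad\Longrightarrow\quad\eta_m=O(\delta).
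\]

\step{Step 1: reduction to one element of $q\sB q$}
Assume that $\eta_m\le\eta_0$, so that $\rho(\col_m)$ and $\rho(\row_m)$ have norm
at most $L+1$. Put
\[
z=\rho(\row_m)\phi(\col_m)q,\qquad z'=q\phi(\row_m)\rho(\col_m).
\]
Then $z-q=O(\eta_0)$, and we choose $\eta_0$ so that $\norm{z-q}\le1$. If $g\in\G$
and $g\col_m=\col_m$, then $\phi(\col_m)\approx\rho(g)\phi(\col_m)q$. The average
of these matrices $g$ is $\col_m\row_m$. Hence
$\phi(\col_m)\approx\rho(\col_m)z$. Likewise $\phi(\row_m)\approx z'\rho(\row_m)$,
and multiplying gives $z'z\approx q$. It is therefore enough to prove that
$z\approx q$. We note that
\begin{equation}\label{e:signs}
\phi(s\col_m)\approx\rho(s\col_m)z\qquad\text{for every diagonal sign matrix }s.
\end{equation}

\step{Step 2: a trace computed in two ways}
There are a power of two $k\ge m^{2/p}/2$ and a matrix $H$, made up of $k$ columns
of the $m\times m$ Walsh--Hadamard matrix, such that
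\[
S=m^{-1/p}H:\ell_2^k\to\ell_p^m
\]
has norm $O(1)$. For $p=2$ take $k=m$; for $p=\infty$ take $k=1$; otherwise use
Bourgain's theorem. By orthogonality and H\"older's inequality,
$R=m^{-1/p'}H^{\sf T}:\ell_p^m\to\ell_2^k$ is a contraction, and $RS=I$. We pad
$S$ and $R$ with zeros so that $\ell_p^m$ is replaced by $\ell_p^n$.

For any linear map $\gamma:\C^k\to\sB$,
\begin{equation}\label{e:trace}
\tau:=\frac1k\sum_{j\le k}\rho(\row(R^{\sf T}e_j))\,\gamma(e_j)
=\frac1k\sum_{i\le m}\rho(e_{1i})\,\gamma(Re_i).
\end{equation}
For each $j$ there is a diagonal sign matrix $s_j$ with $\col(Se_j)=s_j\col_m$ and
$\row(R^{\sf T}e_j)=\row_ms_j$. We shall choose $\gamma$ so that
$\gamma(e_j)\approx\phi(\col(Se_j))$. By \eqref{e:signs}, the first sum in
\eqref{e:trace} then gives $\tau\approx z$. It remains to evaluate the second sum.

\step{Step 3: the case $p=2$}
Regard $S$ as an element of $\B(\ell_2^n)$, and put
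$\gamma(y)=\phi(S)\rho(\col(y))$. Then $\gamma(e_j)\approx\phi(\col(Se_j))$. Each
$\col(Re_i)$ has the form $s\col_m$, so \eqref{e:signs} gives
\[
\gamma(Re_i)z\approx\phi(S)\phi(\col(Re_i))\approx\phi(e_{i1}).
\]
Hence $\tau z\approx q$, that is, $z^2\approx q$. With $w=z-q$ this reads
$2w+w^2\approx0$. As $\norm w\le1$, we get $w\approx0$. This proves the proposition
for $p=2$, for every $L$ and every target algebra.

\step{Step 4: the case $p>2$}
The map $\psi(b)=\phi(SbR)$ is an $(O(1),O(\delta))$-homomorphism on
$\B(\ell_2^k)$. Let $\rho'$ be associated with it by Lemma~\ref{l:rho}. By the case
$p=2$, we have $\psi(\col(y))\approx\rho'(\col(y))$ whenever $y$ is a unit vector
$e_j$ or has all its entries equal to $\pm k^{-1/2}$. Put
\[
\gamma(y)=\rho'(\col(y))\,\phi(\col(Se_1)).
\]
This is linear in $y$. Since $S\col(y)R\,\col(Se_1)=\col(Sy)$, it satisfies
$\gamma(y)\approx\phi(\col(Sy))$ for both kinds of vector $y$. Now $Re_i$ is
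$k^{1/2}m^{-1/p'}$ times a vector of the second kind. Therefore
\[
\rho(e_{1i})\gamma(Re_i)=(SR)_{ii}\,q+O(\delta k^{1/2}m^{-1/p'}).
\]
The projection $SR$ has trace $k$, so the second sum in \eqref{e:trace} gives
\[
\tau=q+O(\delta\,m^{1/p}k^{-1/2})=q+O(\delta).
\]
Thus $z\approx q$.
\end{proof}

\subsection{Arbitrary vectors, and the end of the proof}\label{s:vectors}

\begin{prop}\label{p:vectors}
If $\dim q\sB q\le r^2$, then all rows and columns of norm at most $1$ are good.
\end{prop}

\begin{proof}
By transposition it suffices to treat $\col(x)$ with $\norm x_p\le1$. If $n<8$, it
is a combination of boundedly many matrix units. Otherwise let $d$ be a power of
two with $n/8<d\le n/4$, and put $m=4d$. Splitting $x$ into at most eight pieces
and permuting coordinates, we may assume that $x$ is supported in $[1,d]$.

For $i\le d$, let $m_i\ge1$ be the least power of two with $m_i\ge d|x_i|^p$; if
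$p=\infty$, let $m_i=1$. Then $\sum m_i\le3d$, so there are disjoint sets
$A_i\subseteq[1,m]$ with $|A_i|=m_i$. By Proposition~\ref{p:flat}, the matrices
$\row_{A_i}=m_i^{-1/p'}\sum_{j\in A_i}e_{1j}$ and
$\col_{A_i}=m_i^{-1/p}\sum_{j\in A_i}e_{j1}$ are good. The matrix
$Q=\sum_{i\le d}e_{i1}\row_{A_i}$ is a contraction, and
$Q\col_m=\sum_{i\le d}(m_i/m)^{1/p}e_{i1}$. Hence
\[
\col(x)=DQ\col_m\qquad\text{for a diagonal matrix $D$ with $\norm D\le4$.}
\]

Let $\tilde Q$ be the average of $\rho(g)\phi(Q)\rho(h^{-1})$ over the group of
pairs $(g,h)\in\G\times\G$ with $gQh^{-1}=Q$. Then $\tilde Q\approx\phi(Q)$. This
group allows us to change the sign of a row $i>d$, to change the signs of a row
$i\le d$ and of the columns in $A_i$ together, and to permute $A_i$. By invariance,
the entry $\rho(e_{1i})\tilde Q\rho(e_{j1})$ vanishes unless $i\le d$ and
$j\in A_i$, and in that case it depends only on $i$. So
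\[
\tilde Q=\sum_{i\le d}\rho(e_{i1})z_i\rho(\row_{A_i}),\qquad\text{where}\quad
z_i=\rho(e_{1i})\tilde Q\rho(\col_{A_i})\approx\phi(e_{1i}Q\col_{A_i})\approx q.
\]
It follows that
\[
\phi(\col(x))\approx\rho(D)\tilde Q\rho(\col_m)=\sum_{i\le d}x_i\rho(e_{i1})z_i .
\]
Write $z_i-q=\sum_l\lambda_{il}b_l$ in an Auerbach basis $(b_l)$ of $q\sB q$. The
diagonal matrices $D_l=\diag(\lambda_{il})_i$ have norm $O(\delta)$, and hence so
do the $\rho(D_l)$. The last displayed sum equals
$\rho(\col(x))+\sum_l\rho(D_l)\rho(\col(x))b_l$. Therefore
\[
\norm{\phi(\col(x))-\rho(\col(x))}\le O(\delta)\bigl(1+\norm{\rho(\col(x))}\bigr).
\]
For small $\delta$ this first bounds $\norm{\rho(\col(x))}$, and then shows that
$\col(x)$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ulam}]
Take $\sB=\B(X)$. Idempotents at distance less than $1$ have equal rank, so $q$ has
rank $r$, and Proposition~\ref{p:vectors} applies. By Auerbach's lemma,
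$q=\alpha\beta$ for operators $\alpha:\C^r\to X$ and $\beta:X\to\C^r$ of norm
$O(1)$ with $\beta\alpha=I_r$. Define
\[
U(x\otimes y)=\rho(\col(x))\alpha y,\qquad
V\xi=\sum_ie_i\otimes\beta\rho(e_{1i})\xi .
\]
Then $VU=I$, $UV=\rho(I)$, and $(f\otimes I)V=\beta\rho(\row(f))$. Rows and columns
are good, so $U$ and $V$ have norm $O(1)$. For $a$, $x$ and $f$ of norm at most $1$,
\[
(f\otimes I)V\phi(a)U(x\otimes\,\cdot\,)
\approx\beta\,\phi\bigl(\row(f)a\col(x)\bigr)\alpha\approx f(ax)I_r .
\]
Hence $V\phi(a)U\approx a^{(r)}$, and
$\phi(a)\approx\rho(I)\phi(a)\rho(I)\approx Ua^{(r)}V$.
\end{proof}

This also completes the proof of Theorem~\ref{t:main}.

\subsection{Why amenability is not enough}

For linear maps, the constants in Johnson's theorem depend on the domain only
through its amenability constant. The following example, based on the
interpolation ideas of \cite{KP,RW}, shows that this is false without linearity.

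\begin{eg}\label{e:interp}
Let $1<p<\infty$ and $\theta=1/p$. Consider the Banach algebra of bounded
continuous functions $F:\{0\le\operatorname{Re}\zeta\le1\}\to M_n$ that are
holomorphic in the interior, normed by
\[
\norm F=\sup_{t\in\mathbb R}\max\bigl\{\norm{F(it)}_{\B(\ell_\infty^n)},
\norm{F(1+it)}_{\B(\ell_1^n)}\bigr\}.
\]
Let $\mathsf A_n$ be $M_n$ with the quotient norm induced by $F\mapsto F(\theta)$.
The average of $g\otimes g^{-1}$ over $\G$ is a diagonal of norm $1$ for
$\mathsf A_n$. Stein's interpolation theorem gives
$\norm{F(\theta+it)}_{\B(\ell_p^n)}\le\norm F$. If $F(\theta)=0$, division by a
conformal map onto the disc improves this bound to $O(|t|)\norm F$.

Choose $F_a$ homogeneously in $a$, with $F_a(\theta)=a$ and
$\norm{F_a}\le2\norm a$. Put $t=\pi/\log n$ and $\phi(a)=F_a(\theta+it)$. Then
$\phi:\mathsf A_n\to\B(\ell_p^n)$ is a $(2,O(t))$-homomorphism. Comparison with
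constant functions, and with $n^{-\zeta}\sum_ie_{i1}$, gives
\[
\phi(a)=a+O(t)\quad(a\in\G\cup\{e_{11}\}),\qquad\phi(\col_n)=-\col_n+O(t).
\]
Suppose that a homomorphism $\psi$ is within $\eps$ of $\phi$ on the unit ball. The
average $T$ of $\psi(g)g^{-1}$ over $\G$ is within $\eps+O(t)$ of $I$, and
$\psi(a)T=Ta$ for all $a$. Taking $a=\col_n$ shows that $\eps$ stays bounded away
from $0$ as $n\to\infty$.
\end{eg}

\appendix
\section{Outer automorphisms from the Continuum Hypothesis}

The argument below is Farah's proof \cite{Fa} of the Phillips--Weaver theorem,
which uses only diagonal operators. We recall that N.~C.~Phillips has announced the
extension to $\ell_p$, and we claim no novelty for it.

\begin{prop}\label{p:CH}
Assume CH, and let $E=c_0$ or $E=\ell_p$ with $1<p<\infty$. Then $\Q(E)$ has
$2^{\aleph_1}$ automorphisms, and so it has outer automorphisms.
\end{prop}

\begin{proof}
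The basis of $E$ is shrinking. Hence every operator is a compact perturbation of
one that is block tridiagonal for some partition, and so of an element of some
$\D[\pi]+\D[\pi']$. For $h\in\mathcal H$, let $N_h$ be the group of unimodular
sequences $d$ with $d_i/d_j\to1$ on $\Gamma_h$. If $\Gamma_\pi\setminus\Gamma_h$ is
finite, then $N_h$ commutes with $\D[\pi]$ modulo compact operators.

Each $N_h$ contains a divergent sequence, namely the one equal to $\exp(i\sqrt k)$
on $[h^k(1),h^{k+1}(1))$. Each divergent sequence lies outside some $N_{h'}$. By CH
there are therefore a $\le^*$-increasing cofinal family
$(h_\alpha)_{\alpha<\omega_1}$ and elements
$w^\alpha\in N_{h_\alpha}\setminus N_{h_{\alpha+1}}$.

For $s\in\{0,1\}^\alpha$ and $\alpha<\omega_1$, we construct unimodular sequences
$d^s$ such that $d^s/d^{s|\beta}\in N_{h_\beta}$ for all $\beta<\alpha$. Put
$d^\varnothing=1$, $d^{s0}=d^s$ and $d^{s1}=d^sw^\alpha$. At a limit ordinal take
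$\beta_n\uparrow\alpha$, and write $d^n=d^{s|\beta_n}$ and $g_n=h_{\beta_n}$.
Choose $k_1<k_2<\cdots$ so that, for all $m\le n$, we have $k_{n+1}\ge g_m(k_n)$
and
\[
|d_i^n/d_j^n-d_i^m/d_j^m|\le1/n\qquad\text{for $(i,j)\in\Gamma_{g_m}$ with }i,j\ge k_n.
\]
On $[k_n,k_{n+1}]$ let $d^s$ be a unimodular multiple of $d^n$, with the multiples
chosen to agree at the endpoints. All but finitely many pairs in $\Gamma_{g_m}$ are
separated by at most one endpoint. Splitting the pair there shows that
$d^s/d^m\in N_{g_m}$, as required.

For $\sigma\in\{0,1\}^{\omega_1}$ and $a\in\B(E)$, the class
$[d^{\sigma|\alpha}a(d^{\sigma|\alpha})^{-1}]$ is eventually constant in $\alpha$.
Its eventual value defines an automorphism $\Phi_\sigma$, whose inverse is given by
the conjugate sequences. If $\sigma$ and $\sigma'$ first differ at $\alpha$, choose
disjoint pairs $(i_k,j_k)\in\Gamma_{h_{\alpha+1}}$ on which
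$w^\alpha_{i_k}/w^\alpha_{j_k}$ stays away from $1$. Then $\Phi_\sigma$ and
$\Phi_{\sigma'}$ differ at $[\sum_ke_{i_kj_k}]$. This gives $2^{\aleph_1}$
automorphisms, of which at most $2^{\aleph_0}=\aleph_1$ are inner.
\end{proof}

\begin{thebibliography}{FGVV}

\bibitem[AFT]{AFT} V.~Alekseev, I.~Farah and A.~Thom, Ulam stability for classes of
nuclear $C^*$-algebras, arXiv:2606.03757.

\bibitem[Bo89]{Bo} J.~Bourgain, Bounded orthogonal systems and the
$\Lambda(p)$-set problem, \textit{Acta Math.} \textbf{162} (1989), 227--245.

\bibitem[BDF77]{BDF} L.~G.~Brown, R.~G.~Douglas and P.~A.~Fillmore, Extensions of
$C^*$-algebras and $K$-homology, \textit{Ann. of Math.} \textbf{105} (1977),
265--324.

\bibitem[CHL22]{CHL} Y.~Choi, B.~Horv\'ath and N.~J.~Laustsen, Approximately
multiplicative maps between algebras of bounded operators on Banach spaces,
\textit{Trans. Amer. Math. Soc.} \textbf{375} (2022).

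\bibitem[Ei40]{Ei} M.~Eidelheit, On isomorphisms of rings of linear operators,
\textit{Studia Math.} \textbf{9} (1940), 97--105.

\bibitem[Fa11]{Fa} I.~Farah, All automorphisms of the Calkin algebra are inner,
\textit{Ann. of Math.} \textbf{173} (2011), 619--661.

\bibitem[FGVV]{FGVV} I.~Farah, S.~Ghasemi, A.~Vaccaro and A.~Vignati, Corona
rigidity, arXiv:2201.11618.

\bibitem[Jo67]{J67} B.~E.~Johnson, Continuity of homomorphisms of algebras of
operators, \textit{J. London Math. Soc.} \textbf{42} (1967), 537--541.

\bibitem[Jo88]{J88} B.~E.~Johnson, Approximately multiplicative maps between Banach
algebras, \textit{J. London Math. Soc.} \textbf{37} (1988), 294--316.

\bibitem[JP72]{JP} B.~E.~Johnson and S.~K.~Parrott, Operators commuting with a von
Neumann algebra modulo the set of compact operators, \textit{J. Funct. Anal.}
\textbf{11} (1972), 39--61.

\bibitem[KP79]{KP} N.~J.~Kalton and N.~T.~Peck, Twisted sums of sequence spaces and
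the three space problem, \textit{Trans. Amer. Math. Soc.} \textbf{255} (1979),
1--30.

\bibitem[Ka82]{Ka} D.~Kazhdan, On $\varepsilon$-representations, \textit{Israel J.
Math.} \textbf{43} (1982), 315--323.

\bibitem[Ke]{Ke} A.~S.~Kechris, \textit{Classical Descriptive Set Theory},
Springer, 1995; see 8.38, 18.1, 21.6 and 29.22.

\bibitem[MV19]{MV} P.~McKenney and A.~Vignati, Ulam stability for some classes of
$C^*$-algebras, \textit{Proc. Roy. Soc. Edinburgh Sect.~A} \textbf{149} (2019),
45--59.

\bibitem[Mo21]{Mo} J.~T.~Moore, Some remarks on the Open Coloring Axiom,
\textit{Ann. Pure Appl. Logic} \textbf{172} (2021), 102912.

\bibitem[PW07]{PW} N.~C.~Phillips and N.~Weaver, The Calkin algebra has outer
automorphisms, \textit{Duke Math. J.} \textbf{139} (2007), 185--202.

\bibitem[RW83]{RW} R.~Rochberg and G.~Weiss, Derivatives of analytic families of
Banach spaces, \textit{Ann. of Math.} \textbf{118} (1983), 315--347.

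\bibitem[To]{To} S.~Todorcevic, \textit{Partition Problems in Topology},
Contemporary Mathematics~84, Amer. Math. Soc., 1989.

\bibitem[Va22]{Va} A.~Vaccaro, Trivial endomorphisms of the Calkin algebra,
\textit{Israel J. Math.} \textbf{247} (2022), 873--903.

\bibitem[Ve93]{Ve} B.~Veli\v ckovi\'c, OCA and automorphisms of
$\mathcal P(\omega)/\mathrm{fin}$, \textit{Topology Appl.} \textbf{49} (1993),
1--13.

\end{thebibliography}
\end{document}
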